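\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rew}{\mathrm{rew}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}

\title{A Dichotomy for the Maximum Multiflow Problem:\\ Almost-Linear Time or as Hard as Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the complexity of the maximum multiflow problem in undirected networks for every fixed commodity graph $H$.
Karzanov (1989) and Hirai (2014) showed that the problem has bounded fractionality exactly when the maximal stable sets of $H$ satisfy a condition called (P).
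We show that (P) also determines the running time.
If $H$ satisfies (P), then the exact optimal value, and a multiflow within any inverse-polynomial additive error of it, can be computed deterministically in $m^{1+o(1)}$ time, where $m$ is the number of edges and capacities are polynomially bounded integers.
This includes the case of two disjoint triangles, which had required general linear programming methods.
If $H$ violates (P), then linear programming reduces to the problem with linear blow-up.
The algorithm is built on bidirected flows of pairs of commodities and on an interior point method for flows with approximate side constraints.
\end{abstract}

\section{Introduction}

Which multiflow problems behave like the maximum flow problem?
This question has guided the theory of multiflows from its beginning; see \cite[Part VII]{Sch}.
Its classical form is as follows.
Fix a simple graph $H$ without isolated nodes, the \emph{commodity graph}, on a set $S$ of terminals.
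Given an edge-capacitated undirected network containing $S$, the \emph{maximum multiflow problem} $\mathrm{MMF}(H)$ asks for a maximum fractional packing of paths whose ends are adjacent in $H$.
Hu~\cite{Hu} proved half-integrality for $H=K_2+K_2$, and Lov\'asz~\cite{Lov} and Cherkassky~\cite{Che} proved it for $H=K_n$, the case of free multiflows.
Karzanov~\cite{Kar89} considered the following condition, in which an \emph{anticlique} is a maximal stable set:
\begin{itemize}
\item[(P)] If three distinct anticliques $A,B,B'$ of $H$ pairwise intersect, then $A\cap B=B\cap B'=B'\cap A$.
\end{itemize}
He proved that under (P) the dual has a $1/4$-integral optimal solution, and that otherwise denominators are unbounded.
Hirai~\cite{Hir09,Hir14} identified (P) with the two-dimensionality of a tight span, and showed that it implies the existence of a $1/24$-integral maximum multiflow.

Algorithms have lagged behind this structure theory.
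Karzanov~\cite{Kar98} gave a combinatorial scaling algorithm for the $(2,r)$-metric problem, which is closely related to $K_2+K_r$.
Hirai and Ikeda~\cite{HI} gave one for minimum-cost node-capacitated free multiflows, by viewing the dual as a discrete convex function on a two-dimensional complex.
Such algorithms call a flow subroutine polynomially many times.
For $H=K_3+K_3$ we know of no method besides those for general linear programs or general multicommodity flows, such as the $\tilde O(\sqrt m\,n^{\omega-1/2})$-time algorithm of van den Brand and Zhang~\cite{BZ} for networks of $n$ nodes and $m$ edges.

Recently Chen et al.~\cite{CKLPPS} solved single-commodity flow problems in $m^{1+o(1)}$ time.
For several commodities, comparable bounds are known at low accuracy~\cite{She,CGS} and for certain smooth objectives~\cite{CY}.
There is an obstacle to going further: Itai~\cite{Ita} and Ding, Kyng, and Zhang~\cite{DKZ} showed that directed two-commodity flow is as hard as linear programming.

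We determine exactly where this obstacle begins in undirected networks.
Let $\OPT$ be the optimal value of $\mathrm{MMF}(H)$, and let $C$ be the maximum of the integer capacities.

\begin{theorem}\label{thm:main}
Let $H$ be a fixed commodity graph.
\begin{enumerate}
\item[\rm(1)] Suppose that $H$ satisfies {\rm(P)}.
If $C$ and $1/\varepsilon$ are polynomially bounded in $m$, then a multiflow of value at least $\OPT-\varepsilon$, and the number $\OPT$ itself, can be computed deterministically in $m^{1+o(1)}$ time.
\item[\rm(2)] Suppose that $H$ violates {\rm(P)}.
Consider a system $Ax=b$, $0\le x\le U$, where $A$ is a $\{0,\pm1\}$-matrix with $N$ nonzero entries and no zero row or column, and $b,U$ are integral.
In $O(N)$ time we can either detect that it is infeasible, or construct a number $D$ and an instance of $\mathrm{MMF}(H)$ with $m=O(N)$ and $C=O(NU)$ such that the following hold.
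If the system is feasible, then $\OPT=D$.
Any multiflow of value at least $D-\varepsilon$ yields a vector $0\le x\le U$ with $\|Ax-b\|_\infty=O(N^3\varepsilon)$.
\end{enumerate}
\end{theorem}

A linear feasibility problem with integer data and bounded variables can be put in the form of (2) by expanding its coefficients in binary; see~\cite{DKZ}.
Hence (1) cannot hold for even one graph violating (P), unless linear programs can be solved to high accuracy in almost-linear time.
The multiflow feasibility problem is classified in the same way (Corollary~\ref{cor:feas}).
We do not obtain an exactly optimal multiflow, and we do not treat general weights on terminal pairs.

The main work is in (1).
We first pin each terminal at a point of the two-dimensional complex associated with $H$.
We then improve a multiflow repeatedly, closing a constant fraction of the gap each time.
Two difficulties arise.
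\begin{itemize}
\item On a saturated edge, one commodity must be exchanged for another with no loss of capacity.
This is not an operation on ordinary network flows.
\item A commodity can be renamed at a node by exchanging tails with an existing path.
The weight of that path is a budget shared by all of its nodes, which is not a network constraint either.
\end{itemize}
For the first, we let commodities travel in \emph{pairs}, extending the sum-and-difference idea behind Hu's theorem.
An exchange then becomes a single arc of a bidirected network.
For the second, we show that the budgets need only be respected within a constant factor.
We prove that network flows with such approximate side constraints can be optimized in almost-linear time (Theorem~\ref{thm:side}).
The key step is Lemma~\ref{lem:geodesic}: under (P), a dual solution of the bidirected problem can be rounded so that all paths of the current multiflow become nearly shortest.

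Section~\ref{sec:pre} introduces the complex and flows with side constraints.
Section~\ref{sec:mmf} proves Theorem~\ref{thm:main}.
Two longer proofs are deferred to Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

We write $\|\cdot\|$ for the $\ell_\infty$-norm.
Constants in $O(\cdot)$ may depend on $H$, and running times count arithmetic operations.
We use two standard operations on flows.
Cycles can be canceled in $O(m\log m)$ time~\cite{ST}.
Also, if the supplies (or the demands) of an acyclic flow are divided into $O(1)$ parts, then one sweep in topological order divides the flow accordingly.

\subsection{Anticliques and the complex $\T$}\label{subsec:complex}

Suppose that $H$ satisfies (P).
A \emph{label} is a maximal set of terminals having the same neighborhood in $H$.
Let $X$ be the set of labels, and let $[r]$ be the label of $r\in S$.
Adjacency in $H$ defines a graph on $X$.
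Every anticlique is a union of labels; viewed as a subset of $X$, it is called a \emph{line}.
Two distinct labels are \emph{collinear} if they lie on a common line, that is, if they are not adjacent.

\begin{lemma}\label{lem:lines}
Two distinct lines share at most one label, and pairwise intersecting lines have a common label.
A label outside a line $A$ is collinear with at most one label of $A$, and with none if $|A|=1$.
\end{lemma}
\begin{proof}
Let $i,j\in A\cap B$ with $A\ne B$.
By (P), every line containing one of $i,j$ contains the other.
So $i$ and $j$ have the same neighbors, and $i=j$.
The second assertion now follows from (P).
Suppose that $i\notin A$ is collinear with two labels of $A$, via lines $B$ and $B'$.
Then $B\neq B'$, and (P) gives $i\in B\cap B'\subseteq A$, a contradiction.
The last assertion follows from the maximality of $A$.
\end{proof}

Let $Q$ be the set of $z\in\R^X$ such that $z\le 1/2$ and $z_i+z_j\le0$ for all adjacent $i,j$.
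We call $j$ a \emph{tight neighbor} of $i$ if they are adjacent and $z_i+z_j=0$.
Let $\T$ be the set of $z\in Q$ at which every label has a tight neighbor.
It is a union of $O(1)$ polytopes in $[-1/2,1/2]^X$.
Up to a change of coordinates, $\T$ is the tight span studied in~\cite{Hir09}, and the next lemma is a version of a lemma of Dress~\cite{Dre}.

\begin{lemma}\label{lem:retract}
There is a nonexpansive map $Q\to\T$ that decreases no coordinate.
\end{lemma}
\begin{proof}
For each $i$ in turn, raise $z_i$ to the minimum of $1/2$ and the values $-z_j$ over the neighbors $j$ of $i$.
Each step is nonexpansive and stays in $Q$.
At the end $z\ge-1/2$, and each $i$ has a tight neighbor or satisfies $z_i=1/2$.
In the latter case all its neighbors are tight.
\end{proof}

Let $\Pi$ be the set of unordered pairs $ij$ of labels, where $i=j$ is allowed.
A vector $h\in\R^\Pi$ is \emph{admissible} if
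\begin{equation}\label{eq:adm}
h_{ij}+h_{i'j'}\le0\quad\text{whenever $i,i'$ are adjacent and $j,j'$ are adjacent.}
\end{equation}
In particular, $h_{ij}\le0$ for adjacent $i,j$.
A point $z\in\T$ gives an admissible vector $\hat z$ by $\hat z_{ij}:=z_i+z_j$.
An admissible vector need not be close to any vector of this form.
Nevertheless we can round it to a point $R(h)\in\R^X$, as follows.

The \emph{pairs of a line} $A$ are the pairs of distinct labels of $A$; if $A=\{i\}$, its only pair is $ii$.
The \emph{height} $U_A$ is the maximum of $h_\pi$ over the pairs $\pi$ of $A$.
If two lines are disjoint, then by Lemma~\ref{lem:lines} any pair of one can be matched with any pair of the other as in \eqref{eq:adm}.
Hence the lines of positive height pairwise intersect, and so they have a common label.

Sort the lines as $A_1,A_2,\dots$ by decreasing height, and let $U_k:=\max\{0,U_{A_k}\}$ for $k=1,2$.
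Let $o$ be the common label of $A_1$ and $A_2$ if $U_2>0$, and any label of $A_1$ otherwise.
Define
\begin{equation}\label{eq:round}
2R(h)_i:=\begin{cases}
\phantom{-}U_1+U_2&\text{if $i=o$},\\
\phantom{-}U_1-U_2&\text{if $i\in A_1\setminus\{o\}$},\\
-U_1+U_2&\text{if $i\notin A_1$ and $i$ is collinear with $o$},\\
-U_1-U_2&\text{if $i$ is adjacent to $o$}.
\end{cases}
\end{equation}
The result does not depend on the choices.
Indeed, if $U_2>0$, then $o$ is determined, and $A_1$ is ambiguous only if the two middle values vanish.
If $U_1>U_2=0$, then $A_1$ is determined and $o$ is irrelevant.
If $U_1=0$, then $R(h)=0$.

\begin{lemma}\label{lem:round}
\begin{enumerate}
\item[\rm(1)] On a segment of admissible vectors, $R$ is continuous and piecewise linear, with speed at most $(|U_1'|+|U_2'|)/2$.
In particular, $R$ is nonexpansive.
\item[\rm(2)] $R(\hat z)=z$ for every $z\in\T$.
\end{enumerate}
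\end{lemma}
\begin{proof}
(1) Divide the segment into pieces inside which the order of the numbers $h_\pi$ and $0$ is constant.
On each closed piece, \eqref{eq:round} holds with one choice of $A_1$ and $o$, and each $U_k$ is zero or a fixed coordinate of $h$.

(2) Let $o$ maximize $z$, and let $a:=z_o$.
Since every label has a tight neighbor, we have $a\ge0$ and $z\ge-a$.
Thus $z=-a$ on the neighbors of $o$.
If no label is collinear with $o$, put $A:=\{o\}$ and $b:=a$.

Otherwise let $j$ maximize $z$ among the labels collinear with $o$, let $b:=z_j$, and let $A$ be the line through $o$ and $j$.
A tight neighbor of $j$ is either adjacent to $o$, in which case $b=a$, or lies on a second line through $o$, in which case $b\ge0$.
Let $i$ be collinear with $o$.
Its tight neighbor is not $o$, so $z_i\ge-b$.
If $i\notin A$, then $i$ is adjacent to $j$ by Lemma~\ref{lem:lines}, and $z_i=-b$.
If $i\in A$, then its tight neighbor is outside $A$ and has value $-a$ or $-b$; since $z_i\le b\le a$, we get $z_i=b$.

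Thus $z$ has the form \eqref{eq:round} with $(A_1,U_1,U_2)=(A,a+b,a-b)$.
It remains to compute the heights for $\hat z$.
The line $A$ has height $a+b$.
Every other line through $o$ has height $a-b$, and such a line exists if $b<a$.
Every pair of a line avoiding $o$ contains a neighbor of $o$, so such a line has height at most $0$.
\end{proof}

\subsection{Bidirected flows with side constraints}

Let $B$ be an integer matrix with $M$ columns, each of $\ell_1$-norm at most $2$.
A \emph{bidirected flow} is a vector $\varphi\ge0$ with $B\varphi=0$.
We consider \emph{side constraints}
\begin{equation}\label{eq:side}
a_i\cdot\varphi\le b_i\cdot\varphi+e_i\quad(i\in I),
\end{equation}
where $a_i,b_i,e_i\ge0$.
We assume that each constraint involves $O(1)$ variables, that each variable occurs in $O(1)$ constraints, and that the nonzero entries of $a_i,b_i$ are $\Theta(1)$.
A bidirected flow \emph{has slack} if it satisfies \eqref{eq:side} with every right-hand side halved.

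\begin{theorem}\label{thm:side}
Let $M\le U\le M^{O(1)}$, and let $\gamma\in\R^M$, where $\|\gamma\|\le U$ and $e_i\le U$ for all $i$.
Let $\gamma^*$ be the maximum of $\gamma\cdot\varphi$ over the bidirected flows in $[0,U]^M$ that have slack.
In $M^{1+o(1)}$ time we can deterministically find a bidirected flow $\varphi$ with $\gamma\cdot\varphi\ge\gamma^*-1/U$ that violates each constraint in \eqref{eq:side} by at most $1/U$.
\end{theorem}

Thus a factor $2$ is lost in the side constraints, but none in flow conservation or in the objective.
The proof is in Section~\ref{subsec:side}.

\section{Maximum multiflow problem}\label{sec:mmf}

We assume (P) until Section~\ref{subsec:hard}.
We introduce the pinned problem (Section~\ref{subsec:form}), describe an augmentation step (Section~\ref{subsec:aug}), and bound its progress by duality (Section~\ref{subsec:dual}).
Section~\ref{subsec:algo} removes the pinning.

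\subsection{Problem formulation}\label{subsec:form}

Let $(V,E)$ be an undirected graph with $S\subseteq V$, $m=|E|$, $|V|=O(m)$, and capacities $c:E\to\{1,\dots,C\}$.
Each edge gives two opposite arcs $a$ and $\bar a$.
A \emph{multiflow} $f$ assigns weights $\lambda(P)\ge0$ to paths $P$ between distinct terminals, so that the load $f(e):=\sum_{P\ni e}\lambda(P)$ is at most $c(e)$.
Its \emph{value} is the total weight of the paths whose ends are adjacent in $H$.

We regard paths as directed, and split the weight of each path equally between it and its reverse $\bar P$.
We store $f$ as one flow $f_{rr'}$ for each ordered pair of distinct terminals, where $f_{r'r}$ is the reverse of $f_{rr'}$.
These flows are kept acyclic.
Paths are used only in the analysis.

A \emph{pinning} $z$ assigns a point $z^r\in\T$ to each terminal $r$.
The \emph{reward} $\rew_z(f)$ is the sum of $\lambda(P)\|z^r-z^{r'}\|$ over all paths $P$, where $r,r'$ are the ends of $P$.
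The \emph{pinned problem} is to maximize the reward.
Let $\OPT_z$ be its optimal value.
By the triangle inequality,
\begin{equation}\label{eq:weak}
\OPT_z\le\sum_{uv\in E}c(uv)\|p(u)-p(v)\|
\end{equation}
for every $p:V\to\R^X$ with $p(r)=z^r$ for $r\in S$.

We give each ordered pair $(r,r')$ a \emph{type} $(t,s)$.
This is a pair of adjacent labels with
\begin{equation}\label{eq:type}
z^r_t-z^{r'}_t=\|z^r-z^{r'}\|,\qquad z^r_t+z^r_s=z^{r'}_t+z^{r'}_s=0,
\end{equation}
chosen so that $(r',r)$ has type $(s,t)$.
To find it, order the two terminals and choose $t$ so that the first equation holds, and let $s$ be a tight neighbor of $t$ at $z^{r'}$.
Then $z^{r'}_s-z^r_s\ge z^r_t-z^{r'}_t$.
Equality must hold, which gives \eqref{eq:type}.
Note that
\begin{equation}\label{eq:end}
z^{r'}_i\le z^{r'}_t\quad\text{for every neighbor $i$ of $s$}.
\end{equation}

\subsection{Augmentation via bidirected flow}\label{subsec:aug}

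Fix a pinning $z$ and a multiflow $f$.
If $(r,r')$ has type $(t,s)$, we think of $f_{rr'}$ as a flow of commodity $t$.
We construct a network on $V\times\Pi$.
A unit of flow in the layer $ij$ stands for one unit of commodity $i$ traveling together with one unit of commodity $j$.
There are four kinds of variables.
\begin{itemize}
\item \emph{Fresh flow.} For each $\pi\in\Pi$ and each arc $a$, the variable $n_\pi(a)$ sends flow along $a$ in the layer $\pi$.
\item \emph{Exchange.} For each $(i,j)\in X^2$ and each arc $a$, the variable $x_{i,j}(a)$ sends flow along $a$ in the layer $ij$.
It will be realized by removing commodity $i$ from $\bar a$ and adding commodity $j$ to $a$.
\item \emph{Meeting.} For each $v\in V\setminus S$ and each $i,i',j,j'$ as in \eqref{eq:adm}, one variable takes flow out of both $(v,ij)$ and $(v,i'j')$.
\item \emph{Renaming.} Let $\tau=(r,r',i,j)$, where $(r,r')$ has type $(t,s)$, $i$ is a neighbor of $s$ (possibly $t$), and $j\in X$.
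For $v\ne r'$, the variable $y_\tau(v)$ sends flow from $(v,ij)$ to $(v,tj)$.
In a separate copy of the graph, there is a flow $g_\tau$ with sink $r'$ and variable supplies $\sigma_\tau(v)$ at the nodes $v\ne r'$.
It describes the tails of paths of $f_{rr'}$ that are handed over to commodity $i$.
\end{itemize}
Let $\mathrm{out}(v,\pi)$ be the net outflow at $(v,\pi)$.
We require $\mathrm{out}(v,\pi)=0$ for $v\notin S$, and define the \emph{gain} as $\sum_{r\in S}\sum_\pi\hat z^r_\pi\,\mathrm{out}(r,\pi)$.
Let $G_i$ be the sum of $g_\tau$ over all $\tau$ with third entry $i$.
The side constraints are
\begin{align}
\textstyle\sum_{i,j}g_{(r,r',i,j)}(a)&\le f_{rr'}(a),\label{eq:s1}\\
\sigma_\tau(v)/4\le y_\tau(v),\qquad y_\tau(v)&\le\sigma_\tau(v),\label{eq:s2}\\
\textstyle\sum_j x_{i,j}(\bar a)&\le G_i(a)/4,\label{eq:s3}\\
\textstyle2\sum_\pi\bigl(n_\pi(a)+n_\pi(\bar a)\bigr)&\le c(e)-f(e),\label{eq:s4}
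\end{align}
where $e$ is the edge of $a$.
We call this system $\mathrm{AUG}(f)$.
It is a bidirected flow problem with side constraints and $O(m)$ variables.
Every variable is $O(mC)$ in every solution.

\begin{lemma}\label{lem:sound}
Given a solution of $\mathrm{AUG}(f)$ with gain $\Delta$ that violates each side constraint by at most $\eta$,
we can find a multiflow of reward at least $\rew_z(f)+\Delta-O(mC\eta)$ in $O(m\log m)$ time.
\end{lemma}
\begin{proof}
First suppose $\eta=0$.
By \eqref{eq:s2}, we can add a subflow of $3g_\tau/4$ to $g_\tau/4$ to obtain a flow $\tilde g_\tau$ with supplies exactly $y_\tau$.
Start from the commodities of $f$, and move each $\tilde g_\tau$ from commodity $t$ to commodity $i$.
This is possible by \eqref{eq:s1}, and afterwards commodity $i$ carries at least $G_i/4$.
Next realize the exchanges, which is possible by \eqref{eq:s3}.
No load has changed so far.
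Finally add each $n_{ij}$ to commodity $i$ and to commodity $j$.
By \eqref{eq:s4}, the resulting nonnegative flows $F_i$ $(i\in X)$ jointly respect the capacities.

We compute the net outflows of these flows.
At $v$, the supply $y_\tau(v)$ of $\tilde g_\tau$ cancels the imbalance that the renaming variable causes in commodities $i$ and $t$.
Hence the net outflow of $F_i$ at $v$ has the form $b_i(v)-\sum_{i'}u_{ii'}(v)$.
Here $u_{ii'}(v)=u_{i'i}(v)\ge0$ comes from the meeting variables and is nonzero only for adjacent $i,i'$.
The vector $b_i$ vanishes outside $S$.
It is the sum of three parts: the supplies and demands of $f$, the terms $\mathrm{out}(r,\pi)$, and the transfer of the demand of each $\tilde g_\tau$ at $r'$ from $t$ to $i$.
These parts contribute $\rew_z(f)$, $\Delta$, and, by \eqref{eq:end}, a nonnegative amount to the sum
\[
\sum_{r\in S}\sum_{i\in X}z^r_i\,b_i(r).
\]

Decompose each $F_i$ into paths, possibly of length zero, and discard cycles.
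Each path starts at a terminal, and ends at a terminal or at a meeting.
A path of $F_i$ from $r$ to $r'$ contributes $z^r_i-z^{r'}_i\le\|z^r-z^{r'}\|$ per unit to the above sum.
At a meeting, join a path of $F_i$ from $r$ with a path of $F_{i'}$ from $r'$.
Together they contribute
$z^r_i+z^{r'}_{i'}\le z^r_i-z^{r'}_i\le\|z^r-z^{r'}\|$.
We thus obtain a multiflow of reward at least $\rew_z(f)+\Delta$.
To compute it, cancel cycles, divide each $F_i$ by origin, match the parts at each meeting, and divide again by destination.

For $\eta>0$, first move each $y_\tau(v)$ into $[\sigma_\tau(v)/4,\sigma_\tau(v)]$, and at the end replace negative entries of $F_i$ by zero.
This creates a total imbalance of $O(m\eta)$ and an overload of $O(\eta)$ on each edge.
Discard the paths affected by the imbalance, and divide all weights by $1+O(\eta)$.
Since rewards are at most $mC$, the loss is $O(mC\eta)$.
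\end{proof}

\subsection{Duality}\label{subsec:dual}

Let $\Delta^*$ be the maximum gain of a solution of $\mathrm{AUG}(f)$ that has slack.

\begin{lemma}\label{lem:dual}
There are admissible vectors $h(v)$ $(v\in V)$ with $h(r)=\hat z^r$ for $r\in S$, and nonnegative numbers $w(e)$, $\nu_i(a)$, and $\beta(P)=\beta(\bar P)$, with the following properties.
For each arc $a=uv$ of an edge $e$ and all $i,j\in X$,
\begin{equation}\label{eq:d1}
\|h(u)-h(v)\|\le2w(e),\qquad h_{ij}(v)-h_{ij}(u)\le\nu_i(a).
\end{equation}
For each path $P$ of $f$, from $r$ to $r'$ and of type $(t,s)$, each node $v$ of $P$, each neighbor $i$ of $s$, and each $j\in X$,
\begin{equation}\label{eq:d2}
h_{ij}(v)-h_{tj}(v)+\tfrac14\nu_i(P[v,r'])\le\beta(P).
\end{equation}
Moreover,
\begin{equation}\label{eq:d3}
\sum_e(c(e)-f(e))w(e)+\frac14\sum_P\lambda(P)\beta(P)=2\Delta^*.
\end{equation}
\end{lemma}
\begin{proof}
With the right-hand sides halved, \eqref{eq:s2} says $y_\tau=\sigma_\tau/2$.
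Keep this equation and the conservation law of $g_\tau$, and apply LP duality to the remaining constraints.
Let $h_\pi(v)$ be the multiplier of $\mathrm{out}(v,\pi)=0$, and put $h(r):=\hat z^r$.
Let $\ell_{rr'}(a)$, $\nu_i(a)$, and $w(e)$ be the multipliers of the halved \eqref{eq:s1}, \eqref{eq:s3}, and \eqref{eq:s4}.
For optimal multipliers, the constant term of the Lagrangian is
\[
\Delta^*=\frac12\sum_e(c(e)-f(e))w(e)+\frac12\sum_{r,r'}\ell_{rr'}\cdot f_{rr'},
\]
and its linear part is nonpositive on the cone defined by the kept constraints.

The fresh and exchange variables give \eqref{eq:d1}, and the meeting variables give admissibility.
For $v\neq r'$, take $\sigma_\tau(v)=1$ and $y_\tau(v)=1/2$, and let $g_\tau$ be the unit flow on $P[v,r']$.
This gives
\[
\tfrac12\bigl(h_{ij}(v)-h_{tj}(v)\bigr)+\tfrac18\nu_i(P[v,r'])\le\ell_{rr'}(P).
\]
Put $\beta(P):=2\ell_{rr'}(P)+2\ell_{r'r}(\bar P)$.
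Then \eqref{eq:d3} holds, and so does \eqref{eq:d2} for $v\ne r'$.
For $v=r'$, it follows from \eqref{eq:end}.
\end{proof}

Define $p(v):=R(h(v))$.
By Lemma~\ref{lem:round}, $p(r)=z^r$ for $r\in S$.

\begin{lemma}[Nearly shortest paths]\label{lem:geodesic}
For every path $P$ of $f$ from $r$ to $r'$,
\[
\sum_{uv\in P}\|p(u)-p(v)\|\le\|z^r-z^{r'}\|+O(\beta(P)).
\]
\end{lemma}

It is essential that the error does not grow with the number of edges of $P$.
The proof is in Section~\ref{subsec:geodesic}.

\begin{proposition}\label{prop:pinned}
If $C$ and $1/\varepsilon$ are polynomially bounded in $m$, then for any pinning $z$ a multiflow of reward at least $\OPT_z-\varepsilon$ can be found in $m^{1+o(1)}$ time.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:round} and \eqref{eq:d1}, we have $\|p(u)-p(v)\|\le2w(uv)$.
Write $c=(c-f)+f$ in \eqref{eq:weak}.
Then Lemma~\ref{lem:geodesic} and \eqref{eq:d3} give
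\[
\OPT_z\le2\sum_e(c(e)-f(e))w(e)+\rew_z(f)+O\Bigl(\sum_P\lambda(P)\beta(P)\Bigr)\le\rew_z(f)+O(\Delta^*).
\]
Apply Theorem~\ref{thm:side} to $\mathrm{AUG}(f)$ with a sufficiently large polynomial $U$, and then apply Lemma~\ref{lem:sound}.
As long as the gap $\OPT_z-\rew_z(f)$ exceeds $\varepsilon/2$, this reduces it by a constant factor.
Start from $f=0$, perform $O(\log(mC/\varepsilon))$ rounds, and return the best multiflow found.
\end{proof}

\subsection{Algorithm}\label{subsec:algo}

\begin{proof}[Proof of Theorem~\ref{thm:main} (1)]
Let $Z$ be the set of pinnings with $z^r_{[r]}=1/2$ for all $r\in S$.
It is a union of $O(1)$ polytopes of dimension $O(1)$.
If $z\in Z$ and $r,r'$ are adjacent in $H$, then $\|z^r-z^{r'}\|\ge1$.
Hence $\OPT_z\ge\OPT$ for all $z\in Z$.

We first find a family $\mathcal F$ of $O(\log m)$ multiflows such that
\begin{equation}\label{eq:family}
\max_{f\in\mathcal F}\rew_z(f)\ge\OPT-\varepsilon\quad(z\in Z).
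\end{equation}
For a fixed $f$, the function $z\mapsto\rew_z(f)$ is convex and $O(mC)$-Lipschitz.
On each polytope $K_0$ of $Z$ we run the center-of-gravity method, starting from $K=K_0$.
Apply Proposition~\ref{prop:pinned} with accuracy $\varepsilon/2$ at the centroid of $K$, and add the resulting $f$ to $\mathcal F$.
A subgradient at the centroid gives a halfspace on which $\rew_z(f)\ge\OPT-\varepsilon/2$.
Remove this halfspace from $K$; if the subgradient is orthogonal to $K_0$, remove all of $K$.
Each round reduces the volume by a constant factor~\cite{Gru}.

Let $\delta$ be a small constant multiple of $\varepsilon/(mC)$.
After $O(\log(1/\delta))$ rounds, $K$ contains none of the sets $z+\delta(K_0-z)$ with $z\in K_0$.
So every $z\in K_0$ is within distance $\delta$ of a removed point, and \eqref{eq:family} follows.

For $f\in\mathcal F$, let $\lambda_f(rr')$ be the total weight of its paths between $r$ and $r'$.
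Consider the following linear program of size $O(\log m)$.
Choose convex coefficients $\alpha_f$, and maximize the value of a multiflow in the complete graph on $S$ with capacities $\sum_f\alpha_f\lambda_f$.
Its dual minimizes $\max_f\lambda_f\cdot l$ over the lengths $l\ge0$ under which terminals adjacent in $H$ are at distance at least $1$.

Given such $l$, define $z^r_i$ as $1/2$ minus the $l$-distance from $r$ to the set $i$.
Then $z^r\in Q$, $z^r_{[r]}=1/2$, and $\|z^r-z^{r'}\|\le l(rr')$.
By Lemma~\ref{lem:retract}, we may assume $z\in Z$.
Thus $\lambda_f\cdot l\ge\rew_z(f)$ for every $f$, and by \eqref{eq:family} the program has value at least $\OPT-\varepsilon$.

Replace each edge $rr'$ of the complete graph by the $r$--$r'$ flow of $\sum_f\alpha_ff$.
This turns an optimal solution of the program into a multiflow of the same value in our network.
Finally, $4\OPT$ is an integer by~\cite{Kar89}, so a run with $\varepsilon=1/8$ determines $\OPT$.
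\end{proof}

\subsection{Hardness}\label{subsec:hard}

We encode the system as an acyclic two-commodity problem, in the spirit of~\cite{Ita,DKZ}.
A third commodity then forces the directions of the edges, as in Vygen's reduction for disjoint paths~\cite{Vyg}.

\begin{lemma}\label{lem:six}
If $H$ violates {\rm(P)}, then it has three disjoint edges $s_1t_1,s_2t_2,s_3t_3$ such that, among these six nodes, every neighbor of $s_k$ belongs to $\{t_1,\dots,t_k\}$.
\end{lemma}
\begin{proof}
Take three anticliques $A,B,B'$ violating (P).
If they have no common node, then one node from each pairwise intersection gives a stable set; replace $B'$ by an anticlique containing it.
In either case, after renaming, we can choose $s_1\in A\cap B\cap B'$, $s_2\in(A\cap B)\setminus B'$, and $s_3\in A\setminus B$.
Let $t_1$ be any neighbor of $s_1$.
By maximality, $s_2$ has a neighbor $t_2\in B'$, and $s_3$ has a neighbor $t_3\in B$.
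We have $t_1\notin A\cup B\cup B'$, $t_2\notin A\cup B$, and $t_3\notin A$, so the six nodes are distinct.
The assertion on neighbors follows from the stability of $A,B,B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (2)]
For a column $j$ with $N_j$ nonzero entries, arrange $2N_j$ new variables in a cycle.
They stand alternately for $x_j$ and $U-x_j$.
Let $M_1,M_2$ be the two perfect matchings formed by consecutive variables.
Assign to each nonzero entry its own pair of $M_1$ in the cycle of its column.
From that pair select the copy of $x_j$ or of $U-x_j$, according to the sign of the entry.

Row $i$ now says that a set $Y_i$ of variables has a prescribed sum $b'_i$.
If $b'_i\notin[0,U|Y_i|]$ for some $i$, the system is infeasible.
Otherwise let $Y_0$ be the set of unselected variables, and let $b'_0:=NU-\sum_{i\ge1} b'_i\ge0$.
The system is equivalent to the following one: all variables lie in $[0,U]$, each pair of $M_1$ or $M_2$ has sum $U$, and each $Y_i$ has sum $b'_i$.

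Construct an acyclic digraph as follows, where capacities are $U$ unless stated otherwise.
Each variable $y$ has an arc $y'y''$.
For $k=1,2$, each pair of $M_k$ has a node, with an arc from $s_k$ and arcs to the nodes $y'$ of its two members.
Each $Y_i$ has a node, with arcs from $y''$ $(y\in Y_i)$ and an arc of capacity $b'_i$ to $t_1$.
One more node has arcs from all $y''$ and an arc of capacity $NU$ to $t_2$.
Finally, equalize the entering and leaving capacity at each nonterminal node by an arc from $s_3$ or to $t_3$.

The total capacities at $s_k$ and at $t_k$ are the same number $D_k$, with $D_1=D_2=NU$.
Let $D:=D_1+D_2+D_3$.
Our instance is the underlying undirected network, with edges of capacity zero deleted and the other terminals isolated.
Clearly $\OPT\le D$.

Given a solution of the system, route $y$ units from $s_1$ to $t_1$ and $U-y$ units from $s_2$ to $t_2$ through each arc $y'y''$.
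The unused capacity forms an $s_3$--$t_3$ flow of value $D_3$.
Hence $\OPT=D$.

Conversely, take a multiflow of value at least $D-\varepsilon$, and keep only the paths whose ends are adjacent in $H$.
Each $s_k$ is an end of paths of total weight at least $D_k-2\varepsilon$.
Using Lemma~\ref{lem:six} for $k=1,2,3$ in turn, we see that the $s_k$--$t_k$ paths have weight $D_k-O(\varepsilon)$.
Take a topological order with the $s_k$ first and the $t_k$ last.
Every initial segment that separates these two triples defines a cut of capacity $D$, and every arc lies in such a cut.
A path crossing such a cut backward crosses it at least three times, so these paths have weight $O(\varepsilon)$.
Therefore the \emph{directed} $s_k$--$t_k$ paths have weight at least $D_k-\delta$, where $\delta=O(N\varepsilon)$.

Let $y$ and $\tilde y$ be the weights of the directed paths for $k=1$ and $k=2$ on $y'y''$.
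Up to $\delta$, the values $y$ satisfy the equations for $M_1$ and for the $Y_i$, and the values $\tilde y$ satisfy those for $M_2$.
Also $y+\tilde y\le U$, with total deficiency at most $2\delta$.
So the values $y$ satisfy all equations up to $O(\delta)$.
Read each $x_j$ from one of its copies.
Every other variable is then within $O(N\delta)$ of its intended value, and $\|Ax-b\|=O(N^2\delta)$.
\end{proof}

In the \emph{feasibility problem}, each edge of $H$ has an integer demand, and we ask whether some multiflow meets all demands.

\begin{corollary}\label{cor:feas}
If $H$ has no three pairwise disjoint edges, then feasibility can be decided in $m^{1+o(1)}$ time for polynomially bounded data.
Otherwise, feasibility of the systems in Theorem~\ref{thm:main}~(2) reduces to it in linear time.
\end{corollary}
\begin{proof}
For the second assertion, use the above network with demands $D_1,D_2,D_3$.
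For the first, by the Tutte--Berge formula $H$ is contained in $K_3+K_3$, in $K_5$, in the union of a star and a triangle, or in the union of two stars.

The graph $K_3+K_3$ satisfies (P).
Move each terminal to the end of a new pendant edge whose capacity is its total demand.
The three degrees of a triangle determine its edge weights.
Hence the demands are feasible if and only if $\OPT$ equals their sum.

In the other cases we use the criterion of Karzanov~\cite{Kar87}, which for two stars reduces to the cut condition; see \cite[Chapter 72]{Sch}.
It states that the demands are feasible if and only if, for every map from $V$ to the nodes of $K_{2,3}$, the capacity-weighted sum of distances is at least the demand-weighted sum.

For each node of $K_2+K_3$, take the point of its complex $\T$ that is $1/2$ at this node, $-1/2$ on the rest of its clique, and $0$ on the other clique.
These five points realize half the metric of $K_{2,3}$.
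The proof of Proposition~\ref{prop:pinned} uses no relation between terminals and labels, so it applies to each of the $O(1)$ pinnings $z$ of $S$ at these points.
Let $d_z\in\mathbb Z/2$ be the demand-weighted sum of distances.
If the demands are feasible, then $\OPT_z\ge d_z$ for all these $z$.
If not, then $\OPT_z\le d_z-1/2$ for some $z$, by the criterion and \eqref{eq:weak}.
Accuracy $1/4$ distinguishes the two cases.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Nearly shortest paths (Proof of Lemma~\ref{lem:geodesic})}\label{subsec:geodesic}

Let $(t,s)$ be the type of $P$, and let $\beta:=\beta(P)$.
Identify $P$ with an interval $[0,L]$.
Extend $h$ linearly on each edge, and spread $\nu_i$ uniformly on each arc.
Admissibility and \eqref{eq:d2} are linear conditions on an edge, so they hold at all $\theta\in[0,L]$.
Let $p(\theta):=R(h(\theta))$.
It suffices to bound the length of this curve.

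We say that a pair $\pi$ is \emph{falling at $\theta$} if the total increase of $h_\pi$ on $[\theta,L]$ is at most $4\beta$.
It is \emph{rising at $\theta$} if the total decrease of $h_\pi$ on $[0,\theta]$ is at most $4\beta$.
Thus $\pi$ is falling on a final interval and rising on an initial interval, either of which may be empty.
Let $u_t(\theta)$ be the maximum of $0$ and the heights of the lines through $t$, and define $u_s(\theta)$ likewise.

\begin{claim}
Let $\pi$ be a pair attaining the height of a line $A$ at $\theta$.
\begin{enumerate}
\item[\rm(a)] Suppose $s\notin A$. Then $U_A\le u_t+\beta$. If $t\in A$ or $U_A\ge u_t$, then $\pi$ is falling at $\theta$.
\item[\rm(b)] Suppose $t\notin A$. If $s\in A$ or $U_A\ge u_s$, then $\pi$ is rising at $\theta$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $i$ be a neighbor of $s$.
By \eqref{eq:d2}, we have $h_{ij}\le h_{tj}+\beta$.
If $h_{ij}\ge h_{tj}$ at $\theta$, then $\nu_i([\theta,L])\le4\beta$, and $ij$ is falling by \eqref{eq:d1}.

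If $t\in\pi$, take $i=t$ to obtain (a).
Otherwise, by Lemma~\ref{lem:lines}, we can write $\pi=ij$ with $i$ adjacent to $s$.
If $t$ and $j$ are adjacent, then $h_{tj}\le0$.
If they are collinear, then $tj$ is a pair of a line through $t$.
In both cases $h_{tj}\le u_t$.
Moreover $h_{tj}\le U_A$ if $t\in A$.
This proves (a).
Part (b) is (a) applied to $\bar P$.
\end{proof}

On the interval where a pair $\pi$ is both falling and rising, $h_\pi$ has total variation at most $8\beta$.
Let $W\subseteq\R$ consist of $[0,\beta]$ and, for each $\pi$, all numbers within $\beta$ of a value of $h_\pi$ on this interval.
The measure $|W|$ is $O(\beta)$.

Divide $[0,L]$ into finitely many pieces as in the proof of Lemma~\ref{lem:round}.
Inside a piece, $A_1,A_2,o$ are fixed, and each $U_k$ is either identically zero, or positive and equal to $h_{\pi_k}$ for a fixed pair $\pi_k$ of $A_k$.
By \eqref{eq:round}, we have $2p_t=\epsilon_1U_1+\epsilon_2U_2$ with fixed signs $\epsilon_1,\epsilon_2$.
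Lemma~\ref{lem:round} gives
\[
\|p'\|+p_t'\le\sum_{k=1,2}\frac{|U_k'|+\epsilon_kU_k'}2=\sum_{k=1,2}\max\{0,\epsilon_kU_k'\}.
\]
By \eqref{eq:type}, the integral of $p_t'$ is $-\|z^r-z^{r'}\|$.
So it suffices to show that the right-hand side has integral $O(\beta)$.

Suppose $U_k>0$.
Then $\pi_k$ is falling or rising.
Indeed, this follows directly from the Claim if $A_k$ contains $t$ or $s$.
Otherwise it follows because $A_1$ misses one of $t,s$, so that $U_k\ge u_t$ or $U_k\ge u_s$.
We show that, in addition,
\begin{equation}\label{eq:tri}
\text{$\epsilon_k=+1$ and $\pi_k$ is falling,\quad or\quad $\epsilon_k=-1$ and $\pi_k$ is rising,\quad or\quad $U_k\in W$.}
\end{equation}

\emph{Case 1: $t,s\notin A_1$.}
Then $\pi_1$ is both falling and rising, and $U_2\le U_1\le u_t+\beta\le U_2+\beta$.
Hence $U_1,U_2\in W$.

\emph{Case 2: $t\in A_1$.}
Then $\epsilon_1=+1$ and $\pi_1$ is falling.
Let $U_2>0$.
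If $t\in A_2$, then $t=o$, $\epsilon_2=+1$, and $\pi_2$ is falling.
Otherwise $\epsilon_2=-1$, and $\pi_2$ is rising because $U_2\ge u_s$.

\emph{Case 3: $s\in A_1$.}
Then $\epsilon_1=-1$ and $\pi_1$ is rising.
Let $U_2>0$.
If $s\in A_2$, then $s=o$, $\epsilon_2=-1$, and $\pi_2$ is rising.
Suppose $s\notin A_2$.
Then $\pi_2$ is falling because $U_2\ge u_t$.
If $t$ is collinear with $o$, then $\epsilon_2=+1$.
If not, then $u_t=0$, since every line of positive height contains $o$; hence $U_2\le\beta$ and $U_2\in W$.

This proves \eqref{eq:tri}.
Now fix a pair $\pi$.
The first two alternatives each contribute at most $4\beta$ to the integral.
For the third, consider the interval where $\pi$ is falling.
There $h_\pi$ crosses each level downward at most once more than upward.
Hence its variation while it lies in $W$ is at most $|W|+8\beta$.
The same bound holds on the interval where $\pi$ is rising.
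Summing over the $O(1)$ pairs completes the proof. \qed

\subsection{Flows with side constraints (Proof of Theorem~\ref{thm:side})}\label{subsec:side}

We adapt the potential reduction method of~\cite{CKLPPS}.
The new ingredient is a penalty on the \emph{ratio} of the two sides of each constraint.
This penalty is not convex, but the analysis uses only its gradient.
We need the following data structure.
Here circulations may have negative entries, and $\|\Delta\|_\ell:=\sum_e\ell_e|\Delta_e|$.

\begin{theorem}[{\cite[Definition 3.7 and the theorem following it]{CKLMP}; see also \cite[Theorem 5.2]{KMPS}}]\label{thm:ds}
There are $\chi=M^{o(1)}$ and a deterministic data structure with the following properties.
It is given a digraph with $M$ arcs, lengths $\ell>0$, gradients $g$, a flow $\psi$, and parameters $q,\Gamma,\theta>0$, where the data and $1/\ell$ are polynomially bounded.
It supports updates of the length and gradient of an arc, and a \emph{step}, which does one of the following:
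\begin{itemize}
\item It certifies that no nonzero circulation $\Delta$ has $g\cdot\Delta\le-\chi q\|\Delta\|_\ell$.
\item It adds to $\psi$ a circulation $\Delta$ with $g\cdot\Delta=-\Gamma\le-q\|\Delta\|_\ell$.
It then reports some arcs with their flow values, so that every $\psi_e$ is within $\theta/\ell_e$ of its last reported (or initial) value.
\end{itemize}
In $T$ steps at most $T\Gamma/(q\theta)$ arcs are reported.
Initialization and output of $\psi$ take $M^{1+o(1)}$ time.
Each update, step, and report takes $M^{o(1)}$ amortized time.
\end{theorem}

\paragraph{Reduction to a circulation.}
As in \cite[Section 2.2]{HI}, we pass to the double cover.
Each row $u$ of $B$ gives two nodes $u^+,u^-$, and there is one extra root.
Let $\mathbf 1_u$ denote a unit vector.
A column $\sigma\mathbf 1_u+\sigma'\mathbf 1_v$ with signs $\sigma,\sigma'$ gives the arcs $u^\sigma v^{-\sigma'}$ and $v^{\sigma'}u^{-\sigma}$; the root takes the place of a missing term.
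A circulation $\psi\ge0$ gives a bidirected flow by averaging these two arcs, and every bidirected flow arises by giving them equal values.
We rewrite $\gamma$ and \eqref{eq:side} in terms of $\psi$.
We subdivide loops and parallel arcs, and delete the arcs that lie on no directed cycle.

Let $\eta:=1/(4U)$, and add $\eta$ to every $e_i$.
Using an in-tree and an out-tree of each strong component, construct a positive circulation $\psi^0$.
Scale it by an inverse polynomial so that $\psi^0\le1$, $|\gamma\cdot\psi^0|\le\eta$, and $a_i\cdot\psi^0\le\eta/2$ for all $i$.
Add the side constraints $\psi^0_e/2\le\psi_e$ and $\psi_e\le4U$, and drop the constraints whose left-hand side is identically zero.

Every constraint now reads $A_i(\psi)\le B_i(\psi)$, where $A_i,B_i$ are affine functions with nonnegative coefficients that are positive for $\psi>0$.
Let $\psi^*$ be the sum of $\psi^0$ and the lift of a flow attaining $\gamma^*$.
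Both $\psi^0$ and $\psi^*$ satisfy $A_i\le B_i/2$, and $\gamma\cdot\psi^*\ge\gamma^*-\eta$.
From now on, $M$ denotes the total number of arcs and constraints.

For a polynomially bounded target $F$, we will either find a feasible circulation with $\gamma\cdot\psi\ge F-\eta$, or conclude that $F>\gamma\cdot\psi^*$.
Binary search on $F$ with precision $\eta$ then proves the theorem.

\paragraph{Potential.}
Let $G:=F-\gamma\cdot\psi$ and $\rho_i:=3A_i/(2B_i)$.
Let $k$ be a sufficiently large constant multiple of $\log M$, and define
\[
\Phi(\psi):=3M\ln G-\sum_e\ln\psi_e+\sum_i\rho_i^k.
\]
Its gradient $g$, and our lengths $\ell$, are
\begin{align*}
g_e&=-\frac{3M\gamma_e}{G}-\frac1{\psi_e}+\sum_ik\rho_i^k\Bigl(\frac{\partial_eA_i}{A_i}-\frac{\partial_eB_i}{B_i}\Bigr),\\
\ell_e&:=\frac1{\psi_e}+\sum_ik\rho_i^k\Bigl(\frac{\partial_eA_i}{A_i}+\frac{\partial_eB_i}{B_i}\Bigr).
\end{align*}
We start at $\psi^0$, where $\Phi\le O(M\log M)$, and stop as soon as $G\le\eta$.
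Each step will decrease $\Phi$, and will change $G$ and every $\psi_e$ by a factor of at most $2$.
After a step from a feasible point, the first two terms of $\Phi$ are therefore at least $-O(M\log M)$.
It follows that
\begin{equation}\label{eq:rho}
\sum_i\rho_i^k=O(M\log M).
\end{equation}
By the choice of $k$, this implies $\rho_i\le3/2$.
Thus all iterates are feasible, and $\ell$, $1/\ell$, and $g$ are polynomially bounded.

\begin{claim}
If $F\le\gamma\cdot\psi^*$, then $\Delta:=\psi^*-\psi$ satisfies $g\cdot\Delta\le-\kappa\|\Delta\|_\ell<0$, where $\kappa=\Omega(1/\log^2M)$.
\end{claim}
\begin{proof}
Let $T:=\sum_e\psi^*_e/\psi_e$, $\alpha_i:=A_i(\psi^*)/A_i(\psi)$, and $\beta_i:=B_i(\psi^*)/B_i(\psi)$.
Then $\beta_i\le1+T$.
Since $\rho_i(\psi^*)\le3/4$, we also have $\rho_i\alpha_i\le3\beta_i/4$.

The constraints with $\rho_i<7/8$ together satisfy
\[
\sum k\rho_i^k(\alpha_i+\beta_i)\le2Mk(7/8)^{k-1}(1+T)\le(1+T)/4.
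\]
For the other constraints, $\alpha_i\le6\beta_i/7$, and hence $\alpha_i-\beta_i\le-(\alpha_i+\beta_i)/13$.
Let $Y$ be the sum of $k\rho_i^k(\alpha_i+\beta_i)$ over these.
Using $\gamma\cdot\Delta\ge G$ and $|\Delta|\le\psi^*+\psi$, we obtain
\begin{align*}
g\cdot\Delta&\le-3M+(M-T)+(1+T)/4-Y/13\le-(M+T+Y)/13,\\
\|\Delta\|_\ell&\le(M+T)+(1+T)/4+Y+2k\textstyle\sum_i\rho_i^k.
\end{align*}
The claim follows from \eqref{eq:rho}.
\end{proof}

\paragraph{Implementation.}
Set $q:=\kappa/(2\chi)$, let $\theta$ be a small constant multiple of $q/k$, and set $\Gamma:=q\theta$.
We give the data structure the values $\bar g,\bar\ell$ obtained from the formulas above at $\bar\psi$ and $\bar G$.
Here $\bar\psi$ consists of the last reported flow values, and $\bar G$ is the value of $G$ at the last initialization.
We reinitialize after every $M$ steps.
Each report causes $O(1)$ updates.

Since $\bar\ell_e\ge1/\bar\psi_e$, each $\psi_e$ is within a factor $1\pm\theta$ of $\bar\psi_e$.
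A step $\Delta$ has $\|\Delta\|_{\bar\ell}\le\theta$, so this holds with $2\theta$ along the whole step.
The terms of $\bar g_e$ other than the first have total absolute value at most $\bar\ell_e$.
Hence $3M|\gamma\cdot\Delta|/\bar G\le\Gamma+\theta$, and $G$ stays within a factor $1\pm\theta$ of $\bar G$ for $M$ steps.
Consequently, along every step,
\[
\ell_e=(1\pm O(k\theta))\,\bar\ell_e,\qquad
\bigl|g_e-(\bar G/G)\,\bar g_e\bigr|=O(k\theta)\,\bar\ell_e.
\]

By these estimates and the Claim, a certificate from the data structure implies $F>\gamma\cdot\psi^*$.
Otherwise, integrating $g$ along the step shows that $\Phi$ decreases by at least $(1-\theta)\Gamma-O(k\theta^2)\ge\Gamma/2$.
Since $\Phi$ can decrease by only $O(M\log M)$ in total, there are $M^{1+o(1)}$ steps.
As $\Gamma/(q\theta)=1$, there are at most as many reports.
The number of initializations is $M^{o(1)}$, and the total time is $M^{1+o(1)}$. \qed

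\end{document}
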